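\documentclass{article}
\usepackage{amsmath,amstext,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{{\cal L}}
\newcommand{\SQ}{{\cal Q}}
\newcommand{\SU}{{\cal U}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\textbf{Stable Ergodicity without Domination:\\ the case of H\"older topologies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every small $\al>0$ we construct an area preserving $C^{1+\al}$
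diffeomorphism of the two-torus with no dominated splitting, such that every
area preserving diffeomorphism close to it in the $C^{1+\al}$ topology is
Bernoulli and has only hyperbolic periodic orbits. So, on a closed manifold,
neither conservative robust transitivity nor stable ergodicity forces
domination once the topology is finer than $C^1$. The analogues of Newhouse's
theorem and of Herman's conjecture on elliptic points fail as well.
\end{abstract}

\section{Introduction}

In the $C^1$ topology, a system which cannot be decomposed by any small
perturbation has a dominated splitting. This is due to Ma\~n\'e~\cite{Ma} and
Bonatti--D\'iaz--Pujals~\cite{BDP}, and to Arbieto--Matheus~\cite{AM} for
conservative systems. The proofs use perturbations which are small only in
$C^1$, and they leave open whether the principle itself holds in finer
topologies. For stable ergodicity the question was raised by
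Tahzibi~\cite[Question 2]{T}. We show that the principle fails in some H\"older
topologies, already on the torus $\T^2$.

The main technical result is a Hardy inequality for the second variation of the
action of a twist map. It holds along every orbit of every small perturbation
of one explicit map $f$. These are its consequences in dynamics.

\smallskip
{\it Robustly transitive and stably ergodic diffeomorphisms}

We prove: ``\emph{For every small $\al>0$ there is an area preserving
$C^{1+\al}$ diffeomorphism $f$ of $\T^2$, without dominated splitting, which has
a $C^{1+\al}$ neighborhood where all area preserving diffeomorphisms are
Bernoulli}''. As far as we know, this is the first example on a closed manifold
of a stably ergodic diffeomorphism without domination, in any $C^r$ topology.

\smallskip
{\it Systems far from elliptic points}

We also prove: ``\emph{In that neighborhood every periodic orbit is
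hyperbolic}''. Thus a non-Anosov area preserving map need not be a $C^{1+\al}$
limit of maps with elliptic orbits, in contrast with the $C^1$ theorem of
Newhouse~\cite{N}.

\smallskip
{\it The mechanism, and its limits}

The map $f$ has an aperiodic Cantor set with zero exponents. At distance $d$
from this set it has a hyperbolicity margin of order $d^\al$, measured by the
convexity of the action. A perturbation of size $\eps$ can easily exceed this
margin at individual points. However, an orbit which stays near the Cantor set
must reproduce the sizes of its gaps, and this forces the effect of the
perturbation to cancel along the orbit.

We use the full H\"older norm, for which smooth maps are not dense. Our
neighborhood contains no $C^2$ map, and \emph{the question for $C^2$ or
$C^\infty$ diffeomorphisms remains open}. Precise statements and more history
are in section~\ref{s.dom}.

\section{The Example}

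Put $\ga=2/\al$. We choose first $\ga$ large, then a small $\si$ which is a
negative power of $2$, and finally a small $\eps$. The letters $c_*,C_*$ denote
absolute positive constants. The letters $c,C$ and the constants in $O(\cdot)$
depend only on $\ga$. We write $\Delta\xi_j=\xi_{j+1}-2\xi_j+\xi_{j-1}$.

\subsection{A thin Denjoy set}

Let $\omega=(\sqrt5-1)/2$. Recall that $\|n\omega\|\ge c_*/|n|$ for $n\ne0$, and
that $n$ consecutive points of an orbit of the rotation by $\omega$ are
$C_*/n$-dense in $\T=\R/\Z$. Set
$$t_i=1+i\quad(i\ge0),\qquad t_i=\tfrac32-i\quad(i<0).$$
Blow up each point $i\omega$ to an open interval $I_i$ of length
$\kappa t_i^{-\ga}$, where $\kappa\in[\frac12,1]$ makes the total length $1$.
The complement of these \emph{gaps} is a Cantor set $K\subset\T$ of measure
zero. Let $h:\T\to\T$ collapse the gaps, and let $F:K\to K$ be the Denjoy
homeomorphism, with $h\circ F=h+\omega$.

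The set $K$ lies in the very short arc $\T\setminus I_0$. Arcs between points
of $K$ are taken inside it, and differences of points near $K$ are regarded as
small real numbers. The \emph{$h$-length} of an arc is the length of its image
under $h$. For $y,y'\in K$ let $\tau(y,y')$ be the least $t_i$ such that $I_i$
lies between $y$ and $y'$. Clearly
$$\tau(y,y'')\ge\min\{\tau(y,y'),\tau(y',y'')\},$$
with equality if these two numbers differ. If $\tau\ge4$, applying $F^{\pm1}$ to
both points changes $\tau$ by at most $1$, and changes their distance by a
factor between $(1-1/\tau)^{\ga}$ and its inverse.

\begin{lemma}\label{l.geo}
\begin{itemize}
\item[(a)] The arc between $y,y'\in K$ has $h$-length at most $C_*/\tau$, and
$\frac12\tau^{-\ga}\le|y-y'|\le3\tau^{-\ga}$. Two gaps fill a proportion at
least $1-\al$ of it.
\item[(b)] If three non-overlapping arcs with endpoints in $K$ lie in an arc of
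$h$-length $\vartheta$, two of them have values of $\tau$ differing by at least
$c_*/\vartheta$.
\item[(c)] There is an absolute $C_0\ge1$ such that, for $y\in K$ and $R\ge4$,
some integer $Q$ of prescribed sign has $|Q|\le C_0R$ and
$R\le\tau(y,F^Qy)\le C_0R$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on the $h$-length follows from the density of orbits of the rotation.
Indices of gaps in an arc of $h$-length $\vartheta$ differ by at least
$c_*/\vartheta$. This gives (b), since two of the three largest gaps, one from
each arc, have indices of the same sign. It also shows that, apart from the
largest gap of each sign, the gaps between $y$ and $y'$ have total length at most
$2\kappa\tau^{-\ga}\sum_{k\ge1}(1+c_*k)^{-\ga}\le\al\kappa\tau^{-\ga}$. This
gives (a).

For (c), the gaps with $t_i<R$ cut $K$ into pieces of $h$-length at least
$c_*/R$. The middle third of the piece of $y$ contains a gap with $t_i\le C_*R$.
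The orbit of $y$ visits the part of that piece beyond this gap within $C_*R$
steps, in either direction of time.
\end{proof}

Fix $M=8C_0^2$. Given $y$ and $L\ge2$, let $Q_1,Q_2$ be given by (c) with $R=2L$
and $R=4C_0L$. We call them \emph{lags of scale $L$} at $y$. They satisfy
$|Q_a|\le ML$, $\|Q_a\omega\|\le C_*/L$ and
$|F^{Q_2}y-y|\le|F^{Q_1}y-y|/100$. Also
$L\le\tau(F^jy,F^{j+Q_a}y)\le ML$ for $|j|\le L$.

For small $s>0$ let $\Lambda(s)$ be the power of $2$ with
$\Lambda(s)\le s^{-1/\ga}/(1000M)<2\Lambda(s)$. Three points are
\emph{$L$-spread} if their mutual distances lie in
$[(2ML)^{-\ga},(L/2)^{-\ga}]$. The points $y,F^{Q_1}y,F^{Q_2}y$ are an example.

\begin{lemma}[Three points]\label{l.three}
If $w_0,w_1,w_2\in K$ are $\Lambda(s)$-spread, there are no $w_0',w_1',w_2'\in K$
with $s/2\le|w_a'-w_a|\le2s$ for $a=0,1,2$.
\end{lemma}

\begin{proof}
Put $L=\Lambda(s)$. The three arcs $[w_a,w_a']$ would be disjoint and would lie
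in an arc of $h$-length at most $C_*/L$. By lemma~\ref{l.geo}(a) their values of
$\tau$ would differ by at most $C_*L/\ga$. For large $\ga$ this contradicts
lemma~\ref{l.geo}(b).
\end{proof}

\subsection{The map}

Let $\Psi(x)=A\dist(x,K)^\al$, where $A\ge\ga^2$ is determined by
$\int_{I_i}\Psi=\ga(\ga+1)t_i^{-2}|I_i|$ for all $i$. For $i\ne0$, Taylor's
formula gives
$$0\le|I_{i+1}|-2|I_i|+|I_{i-1}|-\int_{I_i}\Psi\le Ct_i^{-4}|I_i| .$$
Fix an integer $m\ge\ga(\ga+1)+2$. Adding a symmetric tent function on each gap,
we obtain $\psi=\Psi+\psi_1$, with $\psi_1\ge0$ and $\psi_1|_K=0$, such that
$$\int_{I_i}\psi=|I_{i+1}|-2|I_i|+|I_{i-1}|+m\,\delta_{i,0}.$$
The tent on $I_i$ has height $O(|I_i|^{2\al})$. So $\psi_1\in C^{2\al}$ and
$\psi\in C^\al$. Since $K$ has measure zero, $\psi$ has a primitive
$\phi:\T\to\T$, of degree $m$, with
$$\phi(y)=F(y)+F^{-1}(y)-2y\qquad(y\in K).$$
Our example is the area preserving $C^{1+\al}$ diffeomorphism
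$$f(x,p)=(x+p+\phi(x),\;p+\phi(x))$$
of $\T^2$. Its orbits correspond to the sequences in $\T$ with
$\Delta x_j=\phi(x_j)$. Among them are $y_j=F^jy$ and $y_j=F^{-j}y$, for
$y\in K$, which we call \emph{nominal}. Along a nominal orbit
$Df^n=\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$. Hence
\emph{$f$ has no dominated splitting}.

\begin{remark}
The formula $\phi=F+F^{-1}-2\,\mathrm{id}$ is Herman's way of putting a circle
map into a twist map~\cite{H1}. Here it is imposed only on $K$. In the gaps we
choose $\phi'$ positive, and the jump $m$ makes $f$ homotopic to an Anosov map.
\end{remark}

\begin{lemma}\label{l.base}
Let $s$ be small, depending on $\ga$. Let $z_0,\dots,z_3\in K$ satisfy
$|\Delta z_j-\phi(z_j)|\le s$ in $\T$ for $j=1,2$. Then, for one choice of sign,
$|z_{j+1}-F^{\pm1}z_j|\le(3/2)^\ga s$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Let $B_j$ be the oriented arc from $Fz_j$ to $z_{j+1}$, and $B_j'$ the arc from
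$z_{j-1}$ to $F^{-1}z_j$. For $j=1,2$ their signed lengths differ by at most $s$.
Fix a large absolute $N$. For large $\ga$, each gap with $t_i\le N$ is longer
than all the smaller gaps together. So $B_j$ and $B_j'$ contain the same gaps
with $t_i\le N$.

If they contain one, their endpoints correspond up to $h$-distance $C_*/N$. Then
both steps $h(z_{j+1})-h(z_j)$ and $h(z_j)-h(z_{j-1})$ are $C_*/N$-close to
$-\omega$. If they contain none, both steps are $C_*/N$-close to $\omega$. So the
same alternative holds for $j=1$ and $j=2$. Reversing time, we may assume it is
the second.

Now $B_{j-1}=F(B_j')$. Suppose some $B_j$ is longer than $(3/2)^\ga s$. Then
the five arcs have the same orientation and length at least $10s$. Their values
of $\tau$ differ from a common $\tau\ge N$ by at most $C_*(1+\tau/\ga)$. The arcs
$F^{-j-1}B_j$, $j=0,1,2$, are consecutive and do not overlap, and their union has
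$h$-length at most $C_*/\tau$. This contradicts lemma~\ref{l.geo}(b).
\end{proof}

\subsection{The perturbations}

Let $g$ be area preserving and $C^{1+\al}$-close to $f$. Write $g=g_1\circ g_0$,
with $g_0(x,p)=(x,p+\phi(x))$. Then $g_1$ is $C^{1+\al}$-close to
$(x,p)\mapsto(x+p,p)$. So it has a generating function
$\frac12(x'-x)^2+S(x,x')$, where $DS$ is $\Z^2$-periodic and
$\|DS\|_{C^{1+\al}}\le\eps$. The orbits of $g$ correspond to the sequences in
$\T$ with
\begin{equation}\label{e.orbit}
\Delta x_j=\phi(x_j)+\partial_1S(x_j,x_{j+1})+\partial_2S(x_{j-1},x_j).
\end{equation}
Reversing time gives an equation of the same type.

From now on we fix such a $g$ and one of its orbits. Put $d_j=\dist(x_j,K)$ and
$\psi_j=\psi(x_j)$. The linearization of~\eqref{e.orbit} is
$\SL\xi_j=\psi_j\xi_j$, where
$$\SL\xi_j=b_j\xi_{j+1}+b_{j-1}\xi_{j-1}-a_j\xi_j,\qquad
|b_j-1|,\ |a_j-2|\le2\eps .$$
If $\ell_j=x_j'-x_j$ is the difference with another orbit, and is small at the
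times $j-1,j,j+1$, then
\begin{equation}\label{e.diff}
\SL\ell_j=\bar\psi_j\ell_j+O\Big(\eps\max_{|i-j|\le1}|\ell_i|^{1+\al}\Big),
\qquad|\bar\psi_j-\psi_j|\le C|\ell_j|^\al .
\end{equation}
Here $\bar\psi_j$ is the mean of $\psi$ between $x_j$ and $x_j'$.

\section{The Tracking Lemma}

Intervals are now intervals of integers, and $|\cdot|$ is their cardinality. Put
$$\eta=\si^{10},\qquad\beta=\si^{1/3}.$$
An interval $J$ is a \emph{barrier} if $d_j>(100|J|)^{-\ga}$ for at least
$\eta|J|$ times $j\in J$. An interval is \emph{quiet} if it contains no barrier.
In this section, unless we are speaking of barriers, all lengths of intervals
are powers of $2$.

An interval $W$ of length $T\ge1/\eta$ is \emph{tracked} if some nominal sequence
satisfies $|x_j-y_j|\le(10T)^{-\ga}$ for all but $\si^7T$ times $j\in W$. When
$T=1/\eta$ we allow no exceptions.

\begin{theorem}[Tracking Lemma]\label{t.track}
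Every quiet interval of length $T\ge1/\eta$ is tracked.
\end{theorem}

\subsection{Some Lemmas}

In this subsection $W$ has length $T$, and we assume that $W$ and all its
subintervals of length at least $1/\eta$ are tracked. Let $(y_j)$ track $W$, and
put $e_j=x_j-y_j$. Reversing time, we assume $y_j=F^jy_0$. The letter $J$ denotes
a subinterval of $W$ of length $L$, with $1/\si\le L\le\si T$.

\begin{lemma}\label{l.scales}
We have $|e_j|\le\eta^\ga$ on $W$. Also $|e_j|\le\si L^{-\ga}$ for all but $\si L$
times of each $J$.
\end{lemma}

\begin{proof}
Take $J\subset W_0\subset W_1\subset\dots\subset W$, with
$|W_0|=\max\{L/\si,1/\eta\}$ and $|W_{i+1}|=2|W_i|$. The sequences tracking $W_i$
and $W_{i+1}$ are $2(10|W_i|)^{-\ga}$-close at two consecutive times of $W_i$. So
they have the same direction, and $\tau\ge8|W_i|$ between them throughout $W_i$.
Summing their distances gives $|e_j|\le|W_0|^{-\ga}$ at the non-exceptional times
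of $W_0$. Both claims follow.
\end{proof}

A \emph{probe} on $J$ is an integer $Q$ with $J+Q\subset W$ and
$L\le\tau(y_j,y_{j+Q})\le ML$ for all $j\in J$. Lags of scale $L$, of a suitable
sign, are probes. To a probe we associate
$$\la_j=y_{j+Q}-y_j,\qquad\ell_j=x_{j+Q}-x_j,\qquad\rho_j=\ell_j/\la_j .$$
Then $|\la_j|$ is comparable to $L^{-\ga}$, and $\la_{j+1}/\la_j=1+O(1/L)$.

By lemma~\ref{l.scales}, $\rho_j=1+O(\si)$ for all but $2\si L$ times. The next
lemma controls the remaining times. A \emph{dyadic} subinterval is one obtained
by repeated halving.

\begin{lemma}\label{l.gauge}
Every probe on $J$ has $\rho>0$. Put $u=\log\rho$ and $E_t=\{j\in J:|u_j|>t\}$.
\begin{itemize}
\item[(a)] $\sum_J(e^{8|u_j|}-1)\le C_*\sum_J\min\{\beta,|u_j|\}$.
\item[(b)] Let $\xi$ satisfy $|\SL\xi-\psi\xi|\le L^{-2}|\xi|$, or let
$\xi_j=x_{j+Q'}-x_j$ with $J+Q'\subset W$ and $\tau(y_j,y_{j+Q'})\ge L$ on $J$.
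Put $v=\xi/\ell$, $Z=\max_J|v|$ and
$p_j=b_j(\ell_j\xi_{j+1}-\ell_{j+1}\xi_j)$. Then, on $J$,
$$|p_j|\le CZL^{-2\ga-1},\qquad|v_j-v_k|\le CZ\,(|j-k|/L)^{1/2}.$$
\item[(c)] If $u'$ comes from a probe on $J'\subset J$, the oscillation of $u-u'$
on $J'$ is at most $\beta$.
\item[(d)] Call $j$ \emph{regular in $J$} if $|u'_j|\le\si^{1/4}$ for all probes
on all dyadic subintervals $J'\ni j$ of $J$ with $|J'|\ge1/\si$. At most
$\si^{20}|E_\beta|$ times are not regular.
\end{itemize}
\end{lemma}

\begin{proof}
We prove positivity, (a), (b) and (c) by induction on $L$. For $L=1/\si$ we have
$|u|\le C\si$ everywhere, so (a) and (c) hold.

\emph{From (a) to (b), at length $L$.} Suppose that $\xi$ comes from $Q'$. If
$Q'$ is not a probe, then $\tau>(M-1)L$ on $J$. Take the probe $Q_1$ given by the
first lag of scale $L$. Then $Q'-Q_1$ is a probe on $J+Q_1$, so $\xi$ is the sum
of two differences coming from probes. In every case, (a) gives numbers
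$R_j\ge1$ with $\sum_JR_j^8\le CL$ which bound $\rho^{\pm1}$ at the times
$j-1,j,j+1$. When $\xi$ comes from $Q'$, they also bound $cL^\ga|\xi|$ at these
times. By~\eqref{e.diff},
\begin{equation}\label{e.wr}
\begin{split}
v_{j+1}-v_j&=p_j/(b_j\ell_j\ell_{j+1}),\\
p_j-p_{j-1}&=\ell_j\SL\xi_j-\xi_j\SL\ell_j=O(ZL^{-2\ga-2}R_j^3).
\end{split}
\end{equation}
So $p$ has total variation $O(ZL^{-2\ga-1})$. By Jensen's inequality,
$\sum(b_j\ell_j\ell_{j+1})^{-1}\ge cL^{2\ga+1}$. As $|v|\le Z$, the bound on $p$
follows. Hence $|v_{j+1}-v_j|\le CZR_j^2/L$, and Cauchy--Schwarz gives the bound
on $v$.

\emph{Comparison of two probes.} Let $\ell',\la'$ come from a probe on an interval
of length $L$ or $2L$ containing $J$. Put $v=\ell'/\ell$ and $v^0=\la'/\la$. Then
$|v^0|$ is comparable to $1$, and $v^0$ is $C/L$-Lipschitz. Also
$v=v^0(1+O(\si))$ outside $3\si L$ times. By (b), $Z\le C+CZ\sqrt\si$, so $Z\le C$
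and $v=v^0(1+O(\sqrt\si))$ on all of $J$. Hence $\rho'>0$ on $J$, and
$$|u'-u|\le C\sqrt\si,\qquad|(u'-u)_j-(u'-u)_k|\le C(|j-k|/L)^{1/2}.$$
Along a chain of intervals of doubling lengths, the oscillations on the smallest
one add up to at most $C\sum_{k\ge0}\min\{\sqrt\si,2^{-k/2}\}\le\beta$. This gives
positivity at length $2L$, and (c) at length $2L$ for $J'\ne J$. The case $J'=J$
follows in the same way once (b) is known at that length.

\emph{From (c) to (a).} This is the stopping time argument of John--Nirenberg and
Str\"omberg~\cite{JN,S}. On every dyadic $P\subset J$, the function $u$ oscillates
by at most $3\beta$ outside a set of $2\si|P|$ times. For $|P|\ge1/\si$ this
follows from (c) and lemma~\ref{l.scales}. For shorter $P$ there are no
exceptional times.

Let $t\ge\beta$, so that $|E_t|\le2\si|J|$. The maximal dyadic intervals $B$ with
$|B\cap E_t|>|B|/4$ cover $E_t$. The parent $P$ of such a $B$ has a
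non-exceptional time outside $E_t$. Therefore
$|B\cap E_{t+3\beta}|\le2\si|P|\le16\si|B\cap E_t|$. We obtain
\begin{equation}\label{e.tail}
|E_{(3k+1)\beta}|\le(16\si)^k|E_\beta|\qquad(k\ge0),
\end{equation}
which gives (a) and closes the induction.

\emph{Proof of (d).} Put $t=\si^{1/4}$. Suppose $|u'_j|>t$ for a probe on $J'$,
and $j\notin E_{t/2}$. By (c), $|u-u'|>t/2-\beta$ on $J'$, so more than half of
$J'$ lies in $E_{t/4}$. Hence at most $3|E_{t/4}|$ times are not regular. Since
$t/\beta\to\infty$ as $\si\to0$, we conclude by~\eqref{e.tail}.
\end{proof}

Next we show that an orbit cannot often be near a wrong point of $K$.

\begin{lemma}\label{l.snap}
For an interval $U\subset W$ put $N(s)=\#\{j\in U:|e_j|>s\}$ and
$D(s)=\#\{j\in U:d_j>s\}$. If $s\ge(\min\{|U|,\si T\})^{-\ga}$, then
$$N(s)\le C_*D(s/10)+\si^{19}N(\si s).$$
\end{lemma}

\begin{proof}
By lemma~\ref{l.scales} we may assume $s<\eta^\ga$, and all the scales below are
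then at least $1/\si$. Divide $U$ into intervals $J$ of length $\Lambda(s)$. On
each choose a probe with $|Q|\le M|J|$ and $J+Q\subset U$. If $|u_j|>\beta$, then
$|e_j|$ or $|e_{j+Q}|$ exceeds $\si s$. By lemma~\ref{l.gauge}(d), at most
$\si^{19}N(\si s)$ times of $U$ are not regular.

Let $j$ be regular, with $s'=|e_j|>s$. Take lags $Q_1,Q_2$ of scale
$L=\Lambda(s')$ at $y_j$, with the sign that keeps them inside $U$, and put
$Q_0=0$. The lags are probes on the dyadic interval of length $L$ containing $j$.
Hence
$$|e_{j+Q_a}-e_j|\le C\si^{1/4}L^{-\ga}\le s'/10 .$$
By lemma~\ref{l.three}, the three points $x_{j+Q_a}$ cannot all be $s'/10$-close
to $K$. So some $k=j+Q_a$ has $s'/10<d_k\le2s'$. Given $k$, there are at most two
possible values of $L$. For each of them there are at most $C_*$ integers $Q$ with
$|Q|\le ML$ and $\|Q\omega\|\le C_*/L$. So each $k$ comes from at most $C_*$ times
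$j$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.track}}

Let $z_j$ be a point of $K$ nearest to $x_j$. Consider a set of times, contained in
an interval of length $2T$, at which $d_j\le(100T)^{-\ga}$. Suppose that any two
of them are joined by a chain of pairs $j,k$ in the set with
\begin{equation}\label{e.link}
|z_k-F^{k-j}z_j|\le(50T)^{-\ga}.
\end{equation}
Transport all these $z_j$ by $F$ to one fixed time. Each linked pair then has
$\tau\ge47T$, so every pair has $\tau\ge47T$. Thus one nominal sequence is
$(20T)^{-\ga}$-close to $x_j$ at all times of the set.

If $T=1/\eta$, a quiet interval of length $T$ has $d_j\le(100T)^{-\ga}$ at every
time. For small $\eps$, lemma~\ref{l.base} gives~\eqref{e.link} for all
consecutive times, after reversing time if necessary. This starts the induction.

Assume the theorem up to length $T$, and let $W$ be quiet of length $T$. Cover $W$
by half-overlapping intervals of length $\si^2T$. Call $j\in W$ \emph{sharp} if
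\begin{itemize}
\item $|e_j|\le(\si T)^{-\ga}$;
\item $j$ is regular in the intervals of the cover which contain it;
\item $d_{j+Q}\le(100T)^{-\ga}$ whenever $j+Q\in W$ and
$\|Q\omega\|\le1/(\si^2T)$.
\end{itemize}
The first condition fails at most $C\eta T$ times, by lemma~\ref{l.snap}. The
second fails at most $C\si^{20}T$ times. The third involves at most $C\si^{-2}$
values of $Q$. So at most $C\si^8T$ times are not sharp.

\smallskip
{\bf Claim:} \emph{Consecutive sharp times $j<k$ satisfy~\eqref{e.link}.}
\smallskip

We have $k-j\le C\si^8T$, so both times lie in one interval $J$ of the cover. Put
$s=|z_k-F^{k-j}z_j|$. The first condition gives $s\le C(\si T)^{-\ga}$. Suppose
$s>(50T)^{-\ga}$. Then $L=\Lambda(s)$ satisfies $c\si T\le L\le T/(20M)$. Take
lags $Q_1,Q_2$ of scale $L$ at $y_j$ with $J+Q_a\subset W$. Put
$\ell^a_i=x_{i+Q_a}-x_i$ and $\la^a_i=y_{i+Q_a}-y_i$.

Let $\ell,\la$ come from a probe on $J$, and apply lemma~\ref{l.gauge}(b) to
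$v=\ell^a/\ell$. The nominal ratio $v^0=\la^a/\la$ changes by a factor
$1+O(1/|J|)$ at each step. Since $W$ is tracked and
$|\la^a|\ge\frac12(T/20)^{-\ga}$, we have $|v/v^0-1|\le1/20$ outside
$3\si^5|J|$ times of $J$. As in the comparison of two probes, $Z\le C|v^0_j|$ and
$|v/v^0-1|\le1/10$ on all of $J$. Moreover $v_k/v_j=1+O(\si^3)$. Since $j$ and $k$
are regular,
$$3/4\le\ell^a_j/\la^a_j\le5/4,\qquad\ell^a_k=\ell^a_j\,(1+O(\si^{1/4})).$$

Put $Q_0=0$, $w_a=F^{k-j}z_{j+Q_a}$ and $w_a'=z_{k+Q_a}$. The third condition
applies to the $Q_a$ at both times. Also $k-j\le C\si^7L$, so $F^{k-j}$ changes
the differences $z_{j+Q_a}-z_j$ by a factor $1+O(\si^7)$. It follows that the $w_a$
are $L$-spread, and that
$$|(w_a'-w_a)-(w_0'-w_0)|\le C_*(100T)^{-\ga}+C\si^{1/4}L^{-\ga}\le s/2 .$$
As $|w_0'-w_0|=s$, this contradicts lemma~\ref{l.three}. The claim is proved.

Finally, cover a quiet interval of length $2T$ by three half-overlapping intervals
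of length $T$. Their nominal sequences have the same direction, and neighboring
intervals share sharp times. By the claim and the first paragraph, the long
interval is tracked with at most $C\si^8T\le2\si^7T$ exceptions. \qed

\section{A Hardy Inequality}

The second variation of the action along our orbit is
$$\SQ(\xi)=\sum_j\big((a_j+\psi_j)\xi_j^2-2b_j\xi_j\xi_{j+1}\big).$$
Define the \emph{local scale}
$$T_j=\min\{|J|+\tfrac12\dist(j,J):\ J\text{ a barrier}\},$$
with $T_j=\infty$ if the orbit has no barrier.

\begin{theorem}\label{t.hardy}
For every orbit of $g$ and every finitely supported $\xi\ne0$,
$$\SQ(\xi)>\si^\ga\sum_j\xi_j^2/T_j^2 .$$
\end{theorem}

\subsection{Some Lemmas}

The first lemma is the cancellation announced in the introduction. Its right-hand
side contains no term of size $\eps$.

\begin{lemma}\label{l.convex}
Let $W$ be quiet, of length $T\ge\si^{-\ga}$, a power of $2$. Let $U$ be its central
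interval of length $\si^2T$. Put $L=\si^3T$ and $\pi_j=\min\{1,L^2d_j^\al\}$.
Suppose that $\xi>0$ solves $\SL\xi=(\psi-\nu)\xi$ on $W$, with
$0\le\nu_j\le\si^\ga T^{-2}$. Let $0\le\chi\le1$ be supported in the middle half of
$U$, with $|\chi_{j+1}-\chi_j|\le L^{-1}$ and $|\Delta\chi|\le L^{-2}$. Then
$$\sum_j\xi_j\Delta\chi_j\ge AL^{-2}\sum_{j\in U}\xi_j
\big[(c_*\chi_j-C_*\sqrt\al)\,\pi_j-C\si^\ga\big].$$
\end{lemma}

\begin{proof}
By theorem~\ref{t.track}, the lemmas of the previous section apply to $W$. Cover
$U$ by half-overlapping intervals $J$ of length $L$. On each choose a probe with
$|Q|\le ML$ and $J+Q\subset U$, and put
$\theta_j=(|e_j|+|e_{j+Q}|)/|\la_j|$.

\emph{Step 1: the size of the errors.} Put $s_L=\frac12(ML)^{-\ga}$, and let
$0<a\le1$. Integrate lemma~\ref{l.snap} over $|U|^{-\ga}\le s\le as_L$, and use
$N\le|U|$ for smaller $s$. The term $\si^{19}N(\si s)$ is absorbed by the left-hand
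side, and we get
$$\sum_U\min\{a,|e_j|/s_L\}\le C_*\sum_U\min\{a,10d_j/s_L\}+C\si^\ga|U|.$$
Now $\min\{a,x\}\le\sqrt a\,\min\{1,x\}^\al$. Each time is used by at most $C_*$
probes, so
\begin{equation}\label{e.theta}
\sum_J\sum_{j\in J}\min\{a,\theta_j\}\le C_*\sqrt a\sum_U\pi_j+C\si^\ga|U|.
\end{equation}
Since $\min\{\beta,|u_j|\}\le2\min\{\beta,\theta_j\}$, lemma~\ref{l.gauge}(a) gives
\begin{equation}\label{e.u}
\sum_J\sum_{j\in J}(e^{8|u_j|}-1)\le C_*\sqrt\beta\sum_U\pi_j+C\si^\ga|U|.
\end{equation}

\emph{Step 2: normalization of $\xi$.} Take a probe $\ell^*,\la^*,\rho^*$ on the
central interval of length $L^*=\si T$. Put $v=\xi/|\ell^*|>0$.
By~\eqref{e.wr} and~\eqref{e.diff}, a multiple $q$ of the Wronskian $p$ satisfies
$$v_{j+1}-v_j=r_jq_j,\qquad|q_j-q_{j-1}|\le CR_j^3v_j/L^*,\qquad
cR_j^{-2}\le L^*r_j\le CR_j^2 .$$
By Gronwall's lemma, the values of $v+|q|$ on this interval are comparable to one
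another. If $v$ were much smaller than $|q|$ at a time of $U$, then $q$ would keep
its sign and size for a time $cL^*$ on both sides, and $v$ would become negative on
one side. So $v$ is comparable to its maximum on $U$. By lemma~\ref{l.gauge}(b),
after multiplying $\xi$ by a constant we have $\xi=\rho^*(1+O(\sqrt\si))$ on $U$.

The tracking of $W$ has at most $\si^4L$ exceptions. So each $J$ contains a time
where both $|\log\rho^*|$ and $|u|$ are at most $\beta$. By
lemma~\ref{l.gauge}(c),
$$\zeta:=\xi/\rho=1+O(\beta)\quad\text{on }J.$$
By lemma~\ref{l.gauge}(b), the Wronskian of $\ell$ and $\xi$ satisfies
$|p|\le CL^{-\ga-1}$ on $J$.

\emph{Step 3: summation by parts.} Write $\chi=\sum\chi_J$, where $\chi_J\ge0$
vanishes outside $J$ and near its ends, and has $k$-th differences $O(L^{-k})$ for
$k\le2$. Let $\bar\Psi_j$ and $\bar\Psi_j^0$ be the means of $\Psi$ on
$[x_j,x_{j+Q}]$ and $[y_j,y_{j+Q}]$. Since $(y_j)$ is an orbit of $f$, we have
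$\Delta\la_j/\la_j\ge\bar\Psi_j^0$. Put
$$\tilde p_j=\la_j\zeta_{j+1}-\la_{j+1}\zeta_j=p_j/(b_j\rho_j\rho_{j+1}).$$
Then, by~\eqref{e.diff} and because $\psi_1\in C^{2\al}$,
\begin{align*}
(\tilde p_j-\tilde p_{j-1})/\la_j&=\Delta\zeta_j-\zeta_j\Delta\la_j/\la_j,\\
(p_j-p_{j-1})/\la_j&=\rho_j^2\zeta_j\,(\Psi(x_j)-\bar\Psi_j)
+O\big((\eps+L^{-2}+\si^\ga)L^{-2}R_j^3\big).
\end{align*}
Here $\eps$ and $L^{-2}$ are at most $\si^\ga$. Multiply both lines by $\chi_J$ and
sum. By parts, the two left-hand sides differ by at most
$CL^{-2}\sum_J|1-1/(b_j\rho_j\rho_{j+1})|$. We may also replace $\rho^2$ by $1$ in
the second line, and $\zeta$ by $\xi$ in $\sum\zeta\Delta\chi_J$, with errors of
the same kind. We obtain
\begin{equation}\label{e.parts}
\sum\xi\Delta\chi_J\ge\sum\chi_J\,\zeta\,G
-CL^{-2}\sum_J\big(e^{8|u_j|}-1+\si^\ga\big),
\end{equation}
where $G_j=\bar\Psi_j^0-\bar\Psi_j+\Psi(x_j)$.

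\emph{Step 4: the gaps of $K$ nearly maximize the mean of $\Psi$.} We claim that
\begin{equation}\label{e.G}
G_j\ge AL^{-2}\big[c_*\pi_j-C_*\min\{\al,\theta_j\}-C(e^{|u_j|}-1)\big].
\end{equation}
Write $\la=|\la_j|$ and $d=d_j$. Note that $c_*\le L^2\la^\al\le C_*$. If
$\theta_j\le\al$, then $|\bar\Psi_j-\bar\Psi_j^0|\le C_*A\la^\al\theta_j$,
and~\eqref{e.G} follows. In the other case we use two bounds. Two gaps fill a
proportion $1-\al$ of the nominal arc, so
$\bar\Psi_j^0\ge A\la^\al(1-C_*\al)$. On the other hand, by concavity,
\begin{align*}
\bar\Psi_j-\Psi(x_j)&\le A\big[(d+|\ell_j|)^\al-d^\al\big]\\
&\le A\big[(2\la)^\al-\min\{d,\la\}^\al+C\la^\al(e^{|u_j|}-1)\big].
\end{align*}
Subtracting gives~\eqref{e.G}.

Insert~\eqref{e.G} in~\eqref{e.parts} and sum over $J$. Use~\eqref{e.theta} with
$a=\al$, and~\eqref{e.u} with $C\sqrt\beta\le\sqrt\al$. This is the required
inequality, except that the factor $\xi_j$ on the right is replaced by $1$. By Step
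2 and~\eqref{e.u}, restoring that factor only changes the constants.
\end{proof}

In the next lemma we allow two distinguished times $a<b$. We count $\{a\}$ and
$\{b\}$ as additional barriers in the definition of $T_j$, and we set
$$V_j=\min\{T_j^{-2},d_j^\al\}\quad(j\ne a,b),\qquad V_a=V_b=1.$$

\begin{lemma}\label{l.flat}
There is a positive sequence $\chi$ on $\Z$ with
$\Delta\chi_j=(V_j-\si^{11}T_j^{-2})\chi_j$. It satisfies
$\chi_{j\pm1}\le3\chi_j$ and $|\chi_{j+1}-\chi_j|\le C_*\chi_j/T_j$.
\end{lemma}

\begin{proof}
Given $j$, let $J$ realize $T_j$, and let $H(j)$ be the smallest interval
containing $j$ and $J$. As $T$ is $\frac12$-Lipschitz, for $i\in H(j)$ we have
$$\tfrac12\big(|J|+\dist(i,J)\big)\le T_i\le T_j,\qquad|i-j|\le2T_j .$$
At least $\eta|J|$ times of $J$ have $V_i\ge c_*|J|^{-2}$. Let $\zeta$ be finitely
supported. Compare $\zeta_j$ with the value of least modulus at these times, and
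apply Cauchy--Schwarz with the weights $T_i^{1/2}$. This gives
$$\frac{\zeta_j^2}{T_j^2}\le\frac{C_*}{\eta\,T_j^{3/2}}\sum_{i\in H(j)}T_i^{1/2}
\big[(\zeta_{i+1}-\zeta_i)^2+V_i\zeta_i^2\big].$$
For each $i$, the sum of $T_j^{-3/2}$ over the $j$ with $i\in H(j)$ is at most
$C_*T_i^{-1/2}$. Hence
$$\sum\big[(\zeta_{j+1}-\zeta_j)^2+V_j\zeta_j^2\big]
\ge c_*\si^{10}\sum\zeta_j^2/T_j^2 .$$
So the operator $-\Delta+V-\si^{11}T^{-2}$ is positive. A limit of normalized
Dirichlet solutions is then a positive solution $\chi$. The bounds follow from
$|\Delta\chi_j|\le\chi_j/T_j^2$ and positivity, as in Step 2 above.
\end{proof}

\subsection{Proof of Theorem~\ref{t.hardy}}

Put $\nu_j=\si^\ga/T_j^2$, and suppose that the inequality fails. By Sturm's
theorem, a solution of $\SL\xi=(\psi-\nu)\xi$ has $\xi_a=0$, $\xi>0$ on $(a,b)$ and
$\xi_b\le0$, for some $a<b$. Replace $\xi$ by $0$ outside $(a,b)$. Then
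$\SL\xi\ge(\psi-\nu)\xi$ everywhere. Add the barriers $\{a\}$ and $\{b\}$. This can
only decrease $T_j$, so we still have $\nu_j\le\si^\ga/T_j^2$. Let $\chi$ be given
by lemma~\ref{l.flat}.

If $T_j\ge8\si^{-\ga}$, take the interval $W$ centered at $j$ whose length $T$ is
the power of $2$ in $(T_j/8,T_j/4]$. It is quiet, and it contains neither $a$ nor
$b$. Since $T_j$ is Lipschitz, we can select such intervals so that their central
parts $U$ have absolutely bounded overlap and carry a partition of unity
$$1=\varphi_0+\sum_U\varphi_U .$$
Here $\varphi_U\ge0$ is supported in the middle half of $U$ and has $k$-th
differences at most $C_*|U|^{-k}$ for $k\le2$. The remainder $\varphi_0\ge0$ is
supported in $\{T_j\le8\si^{-\ga}\}$.

For each $U\subset(a,b)$, apply lemma~\ref{l.convex} to
$\varphi_U\chi/\max_U\chi$. For the other $U$ there is nothing to estimate. Note
that $\max_U\chi\le2\min_U\chi$. Also, on $U$ the quantity $L^{-2}\pi_j$ is
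comparable, with absolute constants, to
$$V_j'=\min\{(\si^3T_j)^{-2},d_j^\al\}.$$
On the support of $\varphi_0$ we use the direct bound
$$\Delta\xi_j\ge(AV_j'-\nu_j)\xi_j-C\eps(\xi_{j-1}+\xi_j+\xi_{j+1}),$$
with $\eps$ small in terms of $\si$. Adding everything, we get
$$\sum\xi_j\Delta\chi_j\ge\sum\xi_j\chi_j
\big[A(c_*-C_*\sqrt\al)V_j'-C\si^{\ga-6}T_j^{-2}\big].$$
For large $\ga$ we have $A(c_*-C_*\sqrt\al)\ge1$. For small $\si$ we have
$C\si^{\ga-6}<\si^{11}$. Since $V_j'\ge V_j$ wherever $\xi_j>0$, the right-hand
side is strictly larger than $\sum\xi_j\chi_j(V_j-\si^{11}T_j^{-2})$. But this sum
equals the left-hand side, a contradiction. \qed

\section{Stably ergodic diffeomorphisms without domination}\label{s.dom}

Recall that an invariant splitting $TM=E\oplus E'$, into nontrivial bundles, is
\emph{dominated} if for some $n$ we have $\|Df^nv\|\le\frac12\|Df^nv'\|$ for all
unit vectors $v\in E_x$ and $v'\in E'_x$. An area preserving surface diffeomorphism
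has one exactly when it is Anosov. In the $C^1$ topology the picture is as follows.

\begin{itemize}
\item Ma\~n\'e~\cite{Ma}, Bonatti--D\'iaz--Pujals~\cite{BDP}: \emph{robustly
transitive diffeomorphisms have a dominated splitting}.
\item Arbieto--Matheus~\cite{AM}, completed by Avila's regularization~\cite{Av}:
\emph{the same holds for conservative robust transitivity and for stable
ergodicity}. A converse, the density of stable ergodicity under domination, has
been announced by J.~Rodriguez Hertz~\cite{RH}.
\item Newhouse~\cite{N}: \emph{an area preserving surface diffeomorphism is Anosov
or is a limit of maps with elliptic orbits}. Herman~\cite{H2} conjectured, in any
dimension, that conservative systems far from elliptic orbits have a dominated
splitting.
\end{itemize}

In finer topologies, the closest earlier result that we know is due to
Arroyo--Pujals~\cite{AP}. They found $C^2$-robustly transitive non-Anosov maps on
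surfaces \emph{with boundary}, where the boundary forces saddle connections to
persist. The Berger--Carrasco map~\cite{BC} is $C^2$-stably ergodic~\cite{O} and has
no domination inside its center, but it is partially hyperbolic. Non-Anosov maps
conjugate to Anosov maps are classical~\cite{K,E,G}, but those constructions concern
single maps or boundary families, not whole neighborhoods.

\begin{maintheorem}\label{t.main}
There is $\al_0>0$ with the following property. For every $\al\in(0,\al_0)$ there
are an area preserving $C^{1+\al}$ diffeomorphism $f$ of $\T^2$ without dominated
splitting, and a neighborhood $\SU$ of $f$ in the space of area preserving
$C^{1+\al}$ diffeomorphisms with the $C^{1+\al}$ topology, such that for every
$g\in\SU$:
\begin{enumerate}
\item all periodic points are hyperbolic, and any two of them are homoclinically
related;
\item the Lyapunov exponents are nonzero almost everywhere;
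\item $g$ is Bernoulli with respect to area. In particular it is ergodic and
topologically mixing.
\end{enumerate}
\end{maintheorem}

\begin{corollary}
For $1<r<1+\al_0$, the conservative theorems above and Herman's conjecture are false
in the $C^r$ topology.
\end{corollary}

\begin{corollary}
For $f$ as in theorem~\ref{t.main}, the map $k\circ f$ is Bernoulli for every area
preserving $k$ which is sufficiently $C^2$-close to the identity.
\end{corollary}

\subsection{Proof of Theorem~\ref{t.main}}

We use the following form of the Hopf argument. For a hyperbolic periodic point $z$,
let $\Gamma(z)$ be the set of regular points whose Pesin stable and unstable
manifolds meet transversely the unstable and stable manifolds of the orbit of $z$,
respectively.

\begin{theorem}[Pesin~\cite{P}; Rodriguez Hertz--Rodriguez
Hertz--Tahzibi--Ures~\cite{RRTU}]\label{t.hopf}
Let $g$ be a volume preserving $C^{1+\al}$ diffeomorphism with nonzero exponents
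almost everywhere. Then, modulo zero, the manifold is a countable union of sets
$\Gamma(z)$, and $g$ is ergodic on each of them. If all powers of $g$ are ergodic,
then $g$ is Bernoulli.
\end{theorem}

Let $f$ be the map of section~2, and let $\SU$ consist of the maps to which
theorem~\ref{t.hardy} applies. Fix $g\in\SU$.

\smallskip
{\bf 1. Green bundles.} This construction is standard for twist maps
(see~\cite{BM,Ar}). Tangent vectors correspond to solutions of $\SL\xi=\psi\xi$, and
vertical vectors to solutions with $\xi_0=0$. Since $\SQ$ is positive, there is a
unique solution with $\xi_0=1$ and $\xi_{\pm N}=0$. As $N\to\infty$ it converges to
a positive solution $\xi^\pm$. The solutions $\xi^+$ and $\xi^-$ define measurable
invariant line fields $E^s$ and $E^u$. Positivity gives $c\le\xi_1^\pm\le C$, so
these lines have bounded slope.

Apply theorem~\ref{t.hardy} to the sequence which equals $1$ at $0$, solves the
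equation on $(-N,0)$ and on $(0,N)$, and vanishes elsewhere. In the limit,
\begin{equation}\label{e.green}
b_0(\xi_1^--\xi_1^+)\ge\si^\ga/T_0^2 .
\end{equation}
So $\xi_1^->\xi_1^+$, and $E^s\ne E^u$, at every point whose orbit has a barrier.

\smallskip
{\bf 2. Hyperbolicity.} Every periodic orbit has a barrier. Otherwise, by
theorem~\ref{t.track}, it would be tracked on arbitrarily long intervals, and $F$
would have a periodic point. By~\eqref{e.green}, the multipliers along $E^u$ and
$E^s$ are positive and distinct. Their product is $1$, so the orbit is hyperbolic,
with these lines as its unstable and stable directions.

Along an orbit without barriers, for each $s>0$ the times with $d_j>s$ have frequency
at most $\eta$. As $K$ has measure zero, Birkhoff's theorem shows that such orbits
form a null set. So $\log\xi_1^--\log\xi_1^+$ is positive almost everywhere, and so
is its Birkhoff average. That average is the difference of the Lyapunov exponents
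along $E^u$ and $E^s$. This proves item 2.

\smallskip
{\bf 3. Invariant manifolds.} Let $z$ be periodic. The line $E^u$ at a point is the
limit of the vertical lines pushed forward from the past, and the vertical is
transverse to the stable direction along the orbit of $z$. By the inclination lemma,
$W^u(z)$ is everywhere tangent to $E^u$. Likewise $W^s(z)$ is tangent to $E^s$. An
orbit asymptotic to a periodic orbit has a barrier, because being a barrier is an
open condition. Hence every intersection of $W^u(z)$ with the stable manifold of a
periodic point is transverse.

A lift of $W^u(z)$ to $\R^2$ is a Lipschitz graph over an open interval of the
$x$-axis. This interval is $\R$. Indeed, otherwise one branch would converge to a
fixed point of the lifted iterate of $g$ which preserves it. The branch would then lie
in the stable manifold of that point, contradicting transversality. In the same way,
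lifts of stable manifolds are graphs over $\R$.

Lifts of $g$ are at bounded distance from the hyperbolic matrix
$\left(\begin{smallmatrix}1+m&1\\m&1\end{smallmatrix}\right)$. So the unstable graphs
stay at bounded distance from its expanding line, and the stable graphs from its
contracting line. These lines have different finite slopes. Therefore $W^u(z)$ meets
$W^s(z')$, transversely, for all periodic points $z$ and $z'$. This proves item 1.

\smallskip
{\bf 4. Ergodicity.} By item 1 and the inclination lemma, all the sets $\Gamma(z)$
coincide. By item 2 and theorem~\ref{t.hopf}, $g$ is ergodic. Item 1 relates
individual periodic points, not only their orbits, so the same argument applies to
every power of $g$. Hence $g$ is Bernoulli. \qed

\begin{remark}
The exponent $\al$ is used twice in an essential way. It is the order of the margin
$\Psi$, and it is the modulus of continuity of $D^2S$ in~\eqref{e.diff}. The proof
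needs both to be the same, which is why the maps of $\SU$ are no smoother than
$C^{1+\al}$. We do not know whether the theorem holds for every $\al<1$.
\end{remark}

\end{document}
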